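\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Bounded index and higher multiplicity]{Nonlocal $s$-minimal hypersurfaces with bounded index and higher multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a closed Riemannian manifold with heat semigroup $P_t$, the boundary of a set $E$ is called $s$-minimal, $0<s<1$, when
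$$
H^s_E:=\int_0^\infty P_t(\chi_{E^c}-\chi_E)\,\frac{dt}{t^{1+s/2}}=0\quad\text{on }\pp E .
$$
As $s\to1$ this equation approximates the minimal surface equation, and it has been developed as an alternative to the Allen--Cahn approximation. For the latter, Chodosh and Mantoulidis proved that in a generic three-manifold, bounds on energy and Morse index force convergence with multiplicity one.

We prove that the nonlocal version of this theorem is false in every dimension $n\ge2$. Every closed manifold carries an open set of metrics whose generic member has a minimal hypersurface $\Gamma$ with the following property: for each $k\ge2$, the multiple $k\Gamma$ is a limit of $s$-minimal hypersurfaces with bounded energy and bounded index. On the sphere, this open set contains the round metric. All multiplicities come from one positive solution of the equation $\Delta\rho+(|A|^2+\Ric(\nu,\nu))\rho=1/\rho$ on $\Gamma$.
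\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fractional perimeter on closed manifolds}
Minimal hypersurfaces are often constructed as limits of critical points of functionals that are easier to handle than the area. One such functional is the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{crs}. Let $(M,g)$ be a closed connected manifold of dimension $n\ge2$, with heat semigroup $P_t$ and heat kernel $p_t$. Following Caselli, Florit-Simon and Serra \cite{cfs}, we define, up to a constant factor,
$$
\Per_s(E)=\int_0^\infty\Big(\int_E P_t\chi_{E^c}\,dV\Big)\frac{dt}{t^{1+s/2}},\qquad 0<s<1 .
$$
If $\pp E$ is of class $C^2$, then $P_t(\chi_{E^c}-\chi_E)=O(\sqrt t)$ on $\pp E$. We may therefore differentiate under the integral sign. A deformation with exterior normal velocity $h$ changes $\Per_s$ at the rate $\int_{\pp E}H^s_E\,h$, where
\begin{equation}\label{H}
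H^s_E(X)=\int_0^\infty P_t(\chi_{E^c}-\chi_E)(X)\,\frac{dt}{t^{1+s/2}} .
\end{equation}
We call $E$ and $\pp E$ \emph{$s$-minimal} if $H^s_E=0$ on $\pp E$. In that case the second variation is a quadratic form in $h\in H^{(1+s)/2}(\pp E)$. The \emph{Morse index} $\Ind(E)$ is the largest dimension of a subspace on which this form is negative definite.

For each fixed $s$, min-max methods give infinitely many $s$-minimal sets \cite{cfs}. As $s\to1$, the energy $(1-s)\Per_s$ tends to a multiple of the area. Chan, Dipierro, Serra and Valdinoci \cite{cdsv} obtained curvature and sheet separation estimates for stable sets in dimension three which are uniform in this limit. The separation estimates have been extended up to dimension seven by Dipierro, Serra, Tsiamis and Valdinoci \cite{dstv}. Florit-Simon \cite{fs} proved that in a closed three-manifold, $s$-minimal surfaces with bounded energy and index subconverge to a smooth minimal surface, possibly with multiplicity.

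\subsection{The multiplicity question}
Can the multiplicity be excluded for generic metrics? In the two neighbouring theories it can. Suppose that the metric is bumpy, or has positive Ricci curvature. Sharp \cite{sharp} proved that for $3\le n\le7$, minimal hypersurfaces with bounded area and index converge with multiplicity one. Chodosh and Mantoulidis \cite{cm}, building on Wang and Wei \cite{ww}, proved the same for solutions of the Allen--Cahn equation with bounded energy and index when $n=3$. This was their route to the multiplicity one conjecture, which Zhou \cite{zhou} then established in the Almgren--Pitts setting. Allen--Cahn solutions with several layers do exist \cite{pkwy}, but in the setting of \cite{cm} their index must diverge.

The estimates of \cite{cdsv} are the nonlocal counterparts of those used in \cite{cm}, so one might expect the same conclusion. Our first result shows that it fails. Metrics are smooth and carry the $C^\infty$ topology.

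\begin{teo}\label{teo1}{\bf (Failure of multiplicity one)}
Let $M$ be a closed connected manifold of dimension $n\ge2$. There are a nonempty open set $\cU$ of metrics on $M$ and a residual subset $\mathcal G\subset\cU$ such that each $g\in\mathcal G$ has a connected, embedded, two-sided minimal hypersurface $\Gamma$ with the following property.

For every $k\ge2$ there are $s_k<1$, $C_k<\infty$ and $s$-minimal sets $E_s$, $s_k<s<1$, such that
$$
(1-s)\Per_s(E_s)+\Ind(E_s)\le C_k ,
$$
and $\pp E_s$ consists of $k$ disjoint normal graphs over $\Gamma$ which tend to zero in $C^3(\Gamma)$ as $s\to1$.

If $M=S^n$, the set $\cU$ can be chosen to contain the round metric.
\end{teo}

In particular $\pp E_s\to k\Gamma$ as varifolds. Bumpy metrics are generic \cite{white}, and metrics near the round one have positive Ricci curvature. Thus multiplicity one fails even when both hypotheses of \cite{cm} hold. The theorem concerns sequences with bounded index, and makes no assertion about the particular solutions selected by min-max.

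\subsection{Hypersurfaces with $k$ sheets}
Let $\Gamma\subset M$ be a closed, connected, embedded minimal hypersurface with unit normal $\nu$. Write
$$
V=|A_\Gamma|^2+\Ric(\nu,\nu),\qquad L=-\Delta_\Gamma-V .
$$
We look for sheets at heights $\sqrt{1-s}\,f_i$ over $\Gamma$, with $f_1<\dots<f_k$. In the limit they must satisfy
\begin{equation}\label{system}
\Delta_\Gamma f_i+Vf_i=2\sum_{j\ne i}\frac{(-1)^{i+j+1}}{f_i-f_j},\qquad i=1,\dots,k .
\end{equation}
In Euclidean space, with $V=0$, this system was found by D\'avila, del Pino and Wei \cite{dpw}. They constructed a two-sheeted $s$-minimal surface in $\R^3$ and two-sheeted cones, and derived \eqref{system} formally for general $k$. We use their ansatz $f_i=a_i\rho$, in which
\begin{equation}\label{rho}
\Delta_\Gamma\rho+V\rho=\frac1\rho,\qquad \rho>0\quad\text{on }\Gamma,
\end{equation}
and $a$ is a critical point of the function
$$
W(a)=\tfrac12|a|^2-U(a),\qquad U(a)=2\sum_{i<j}(-1)^{i+j+1}\log(a_j-a_i),
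$$
on $\Lambda_k=\{a\in\R^k:a_1<\dots<a_k\}$.

We shall see that $W$ attains its minimum. For each $k$ we fix a minimizer $a^*$, and let $\mu_1,\dots,\mu_k$ be the eigenvalues of $-D^2U(a^*)$. Minimality gives $\mu_j\ge-1$. The values $0$ and $1$ always occur, with eigenvectors $(1,\dots,1)$ and $a^*$. Given a solution $\rho$ of \eqref{rho}, let
$$
-1=\kappa_1<\kappa_2\le\kappa_3\le\cdots
$$
be the eigenvalues of $L\varphi=\kappa\rho^{-2}\varphi$. The first eigenfunction is $\rho$ itself. We say that $(\Gamma,\rho)$ is \emph{$k$-regular} if
\begin{equation}\label{reg}
\kappa_l\ne\mu_j\quad\text{for all } l\ge2,\ 1\le j\le k,
\end{equation}
and we put $N_k=\#\{(j,l):\kappa_l\le\mu_j\}$.

\begin{teo}\label{teo2}{\bf (The $k$-sheet $s$-minimal hypersurface)}
Let $k\ge2$, and let $\rho$ be a solution of \eqref{rho} such that $(\Gamma,\rho)$ is $k$-regular. If $k$ is odd, assume that $\Gamma$ separates $M$. Then for all $s$ close to $1$ there is an $s$-minimal set $E_s$ whose boundary is the union of the normal graphs of $k$ functions
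$$
u_i=\sqrt{1-s}\,\big(a_i^*\rho+o(1)\big)\quad\text{in }C^3(\Gamma),\qquad\text{as }s\to1.
$$
Moreover, $(1-s)\Per_s(E_s)$ is bounded, and
$$
N_k-(k-2)\le\Ind(E_s)\le N_k .
$$
\end{teo}

For $k=2$ the index is exactly $\Ind(L)+\Ind(L-\rho^{-2})$. This formula shows where the two approximations differ. Allen--Cahn layers interact exponentially, and linearizing the interaction produces a potential that diverges logarithmically. Nonlocal sheets interact through a power of their distance, and the potential $\rho^{-2}$ stays bounded.

Equation \eqref{rho} forces $\Gamma$ to be unstable, since $\int_\Gamma\rho L\rho<0$. Multiple sheets over \emph{stable} minimal surfaces are the subject of recent work of De Gaspari, Dipierro, Savin and Valdinoci \cite{ddsv}. The two-sheeted cones of \cite{dpw} collapse to a doubled hyperplane (see also \cite{dstv}). They are symmetric examples, and do not address generic metrics.

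Two points in the proof may be useful elsewhere. First, we write $(1-s)H^s_E$ as an average over scales with respect to a probability measure. In suitable Besov spaces, the singular integral estimates then follow from the triangle inequality, uniformly as $s\to1$. Second, the $k$-sheet construction proposed in \cite{dpw} requires $a^*$ to be nondegenerate. We show instead that $W$ has finitely many critical points, which is enough for a variational reduction.

Section~\ref{sect scheme} reduces Theorem~\ref{teo2} to four propositions, which are proved in Sections~\ref{sect balance}--\ref{sect index}. Theorem~\ref{teo1} is deduced in Section~\ref{sect generic}. The Appendix collects the facts about function spaces.

\section{Scheme of the proof of Theorem \ref{teo2}}\label{sect scheme}

Set $\ve=1-s\in(0,\frac12]$ and $\sigma=1-\ve/2$. We use Fermi coordinates $(x,z)$ around $\Gamma$. In them $g=\gamma_z+dz^2$ and $dV=J(x,z)\,dx\,dz$, where $dx$ is the volume element of $\Gamma$ and $J(x,0)=1$.

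For small functions $u_1<\dots<u_k$, let $E_u$ be the set bounded by their graphs which contains $\{u_1<z<u_2\}$. When $k$ is odd, this uses that $\Gamma$ separates. The exterior normal of $E_u$ points upwards on the sheets of even index, and downwards on the others. Hence the $L^2(\Gamma)$ gradient of
$$
I_\ve(f)=\frac{\sqrt\pi}2\Per_s(E_{\sqrt\ve f})
$$
is the operator with components
\begin{equation}\label{F}
F_{\ve,i}(f)(x)=\frac{\sqrt{\pi\ve}}2\,(-1)^iJ(x,u_i(x))\,H^s_{E_u}(x,u_i(x)),\qquad u=\sqrt\ve f .
\end{equation}
We have to solve $F_\ve(f)=0$.

Let $\Pi_0$ be the spectral projection of $-\Delta_\Gamma$ on $[0,1)$, and for $j\ge1$ let $\Pi_j$ be the one on $[4^{j-1},4^j)$. The norm
$$
\|v\|_b=\sum_{j\ge0}2^{jb}\|\Pi_jv\|_{L^2(\Gamma)}
$$
defines the Besov space $B^b=B^b_{2,1}(\Gamma)$. We fix $m=n+3$ and take
$$
\cX=B^{m+2-\ve},\qquad \cY=B^m\subset C^3(\Gamma).
$$
The same letters are used for $\R^k$-valued functions. For a function of $r\in(0,1)$ we write
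$$
[h]_\ve=\ve\int_0^1h(r)\,r^{\ve-1}\,dr .
$$
This is an average, and $[r^b]_\ve\le\ve/b$ for $b>0$. The role of $-\Delta_\Gamma$ is played by
$$
\cA_\ve=\big[\,r^{-2}(1-e^{r^2\Delta_\Gamma})\,\big]_\ve .
$$
By Lemma~\ref{symbol}, $1+\cA_\ve:\cX\to\cY$ is an isomorphism with bounds independent of $\ve$.

The first proposition concerns the heights of the sheets.

\begin{prop}\label{prop balance}
The function $W$ attains its minimum on $\Lambda_k$, and it has only finitely many critical points.
\end{prop}

The second one identifies \eqref{system} as the limit equation. For $R>1$ let
$$
\cO_R=\{f\in\cX:\ \|f\|_\cX<R,\ \ f_{i+1}-f_i>1/R\ \text{ for }1\le i<k\}.
$$

\begin{prop}\label{prop expansion}
Fix $R$. For small $\ve$, the map $F_\ve:\cO_R\to\cY$ is of class $C^1$, and
$$
F_\ve(f)=\cA_\ve f-Vf+\nabla U(f)+\cR_\ve(f),
$$
where
$$
\sup_{f\in\cO_R}\Big(\|\cR_\ve(f)\|_\cY+\|D\cR_\ve(f)\|_{\cX\to\cY}\Big)\to0\quad\text{as }\ve\to0 .
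$$
\end{prop}

By Proposition~\ref{prop balance} and \eqref{reg}, there is a closed ball $D\subset\Lambda_k$ centered at $a^*$ with two properties:
\begin{itemize}
\item $a^*$ is the only minimum point of $W$ in $D$;
\item for $a\in D$, no eigenvalue of $-D^2U(a)$ equals any $\kappa_l$ with $l\ge2$.
\end{itemize}
Define
$$
T_\ve(a)=\cA_\ve-V+\rho^{-2}D^2U(a),\qquad
\cN=\Big\{\psi:\int_\Gamma\frac\psi\rho=0\Big\},\qquad
\cN^*=\Big\{h:\int_\Gamma h\rho=0\Big\},
$$
where $\psi$ and $h$ take values in $\R^k$. Let
$$
Ph=h-\frac1{|\Gamma|\,\rho}\int_\Gamma h\rho
$$
be the projection onto $\cN^*$.

\begin{prop}\label{prop linear}
For small $\ve$ and all $a\in D$, the operator $PT_\ve(a):\cX\cap\cN\to\cY\cap\cN^*$ is invertible. The norm of its inverse is bounded independently of $\ve$ and $a$.
\end{prop}

The last proposition gives the index.

\begin{prop}\label{prop index}
Suppose that $F_\ve(f_\ve)=0$ and $\|f_\ve-a^*\rho\|_\cX\to0$. Then, for small $\ve$,
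$$
N_k-(k-2)\le\Ind(E_{\sqrt\ve f_\ve})\le N_k .
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{teo2}]
We use a variational Lyapunov--Schmidt reduction, looking for $f=a\rho+\psi$ with $a\in D$ and $\psi\in\cX\cap\cN$. Fix $R$ so that $f\in\cO_R$ whenever $\|\psi\|_\cX$ is below a fixed small constant. Let $\delta_\ve\to0$ be the sum of $\ve$ and the supremum in Proposition~\ref{prop expansion}.

Since $L\rho=-1/\rho$ and $\nabla U$ is homogeneous of degree $-1$, we have
$$
L(a\rho)+\nabla U(a\rho)=-\frac{\nabla W(a)}\rho .
$$
Therefore
\begin{equation}\label{split}
F_\ve(a\rho+\psi)=-\frac{\nabla W(a)}\rho+T_\ve(a)\psi+G_\ve(a,\psi),
\end{equation}
where
$$
G_\ve=(\cA_\ve+\Delta_\Gamma)(a\rho)+\big\{\nabla U(a\rho+\psi)-\nabla U(a\rho)-D^2U(a\rho)\psi\big\}+\cR_\ve(a\rho+\psi).
$$
By Lemma~\ref{symbol} and \eqref{comp},
$$
\|G_\ve\|_\cY\le C(\delta_\ve+\|\psi\|_\cX^2),\qquad
\|D_\psi G_\ve\|_{\cX\to\cY}\le C(\delta_\ve+\|\psi\|_\cX).
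$$
The projection $P$ annihilates the first term in \eqref{split}. Thus $PF_\ve(a\rho+\psi)=0$ is equivalent to
$$
\psi=-(PT_\ve(a))^{-1}PG_\ve(a,\psi).
$$
By Proposition~\ref{prop linear}, the right hand side is a contraction of the ball $\|\psi\|_\cX\le C_1\delta_\ve$, if $C_1$ is large and $\ve$ is small. Its fixed point $\psi_\ve(a)$ is of class $C^1$ in $a$, by the implicit function theorem. From \eqref{split},
$$
F_\ve(a\rho+\psi_\ve(a))=\frac{c_\ve(a)}\rho,\qquad c_\ve(a)=-\nabla W(a)+O(\delta_\ve)\in\R^k,
$$
uniformly in $D$.

Let $\Phi_\ve(a)=I_\ve(a\rho+\psi_\ve(a))$. The derivatives of $\psi_\ve$ with respect to $a$ belong to $\cN$, so $\nabla\Phi_\ve=|\Gamma|\,c_\ve$. Hence
$$
\Phi_\ve(a)-\Phi_\ve(a^*)\to-|\Gamma|\,\big(W(a)-W(a^*)\big)\quad\text{uniformly in }D .
$$
It follows that a maximum point $a_\ve$ of $\Phi_\ve$ in $D$ tends to $a^*$. In particular it is interior for small $\ve$, and $c_\ve(a_\ve)=0$. So $f_\ve=a_\ve\rho+\psi_\ve(a_\ve)$ solves $F_\ve(f_\ve)=0$, and $\|f_\ve-a^*\rho\|_\cX\to0$.

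Take $E_s=E_{\sqrt\ve f_\ve}$. Its index is given by Proposition~\ref{prop index}. The area of $\pp E_s$ is bounded, and the standard estimate $\|P_t\chi_E-\chi_E\|_{L^1}\le C\sqrt t\,|\pp E|$ for $t\le1$ gives
$$
\int_{E_s}P_t\chi_{E_s^c}\,dV\le C\min(\sqrt t,1).
$$
Hence $\ve\Per_s(E_s)\le C$.
\end{proof}

\section{The balancing conditions}\label{sect balance}

\begin{proof}[Proof of Proposition \ref{prop balance}]
\

\noindent{\bf Existence of a minimum.} For symmetric configurations this is proved in \cite{dpw}; we need it on all of $\Lambda_k$. Write
$$
W=\tfrac12|a|^2+2\log Z,\qquad Z=\prod_{p<q}(a_q-a_p)^{(-1)^{p+q}} .
$$
Fix $i<k$, and group the indices in pairs $\{p,p+1\}$ with $p\equiv i \pmod 2$. Only the indices $1$ and $k$ can be left alone. Two different pairs, with $p<q$, contribute to $Z$ the factor
$$
\frac{(a_q-a_p)(a_{q+1}-a_{p+1})}{(a_{q+1}-a_p)(a_q-a_{p+1})}\ge1 .
$$
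A pair together with a lone index $1$ or $k$ contributes, respectively,
$$
\frac{a_{p+1}-a_1}{a_p-a_1}\ge1\qquad\text{or}\qquad\frac{a_k-a_p}{a_k-a_{p+1}}\ge1 .
$$
The remaining factors are $(a_{p+1}-a_p)^{-1}$ for each pair, and $(a_k-a_1)^{-1}$ if both $1$ and $k$ are alone. Consequently, for every $i<k$,
$$
W(a)\ge\tfrac12|a|^2-2k\log(1+2|a|)-2\log(a_{i+1}-a_i).
$$
So the sublevel sets of $W$ are compact in $\Lambda_k$, and the minimum is attained.

\medskip
\noindent{\bf Finiteness.} Let $\mathcal C$ be the set of $a\in\mathbb C^k$ with distinct entries such that
\begin{equation}\label{balance}
a_i=2\sum_{j\ne i}\frac{(-1)^{i+j+1}}{a_i-a_j},\qquad i=1,\dots,k .
\end{equation}
It contains the critical points of $W$. We claim that $\mathcal C$ is bounded.

Given $a\in\mathcal C$, join $i$ and $j$ when $|a_i-a_j|<1$, and let $S$ be a connected component of the resulting graph. Sum \eqref{balance} over $i\in S$. The terms with $j\in S$ cancel in pairs, and each of the others has modulus at most $2$. Thus $|\sum_{i\in S}a_i|\le2k^2$. The points $a_i$, $i\in S$, are within distance $k$ of each other, so $|a_i|\le2k^2+k$. This proves the claim.

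The set $\mathcal C$ is constructible, being defined by polynomial equations and inequations. By Chevalley's theorem, its projection on each coordinate is a finite or cofinite subset of $\mathbb C$. These projections are bounded, so they are finite, and so is $\mathcal C$.
\end{proof}

\section{Expansion of the nonlocal mean curvature}\label{sect expansion}

Here we prove Proposition~\ref{prop expansion}. The number $R$ is fixed, $f\in\cO_R$ and $u=\sqrt\ve f$. Constants do not depend on $\ve$, $r$ or $f$. Norms are estimated in finitely many charts of $\Gamma$, in which $\nabla$ denotes the coordinate differential.

\subsection{Splitting of the operator}
For any small $\eta>0$ and $0<t\le1$ we can write $p_t=p_t^0+p_t^1$, with
$$
p^0_t(X,Y)=(4\pi t)^{-n/2}e^{-d(X,Y)^2/4t}\,\Theta(t,X,Y).
$$
Here $\Theta$ and $p^1$ are smooth on $[0,1]\times M\times M$, $\Theta$ is supported in $\{d<\eta\}$, $\Theta(0,X,X)=1$, and $p^1$ vanishes to infinite order at $t=0$. This is the heat kernel expansion \cite[Theorem 2.30]{bgv}, summed by Borel's lemma. The functions in $\cO_R$ are uniformly Lipschitz, so we can choose $\eta$ such that
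\begin{equation}\label{gap}
f_j(y)-f_i(x)\ge\frac1{2R}\quad\text{if } j>i\text{ and }d_\Gamma(x,y)\le2\eta .
\end{equation}

Near $\Gamma$ we have, almost everywhere,
\begin{align*}
(-1)^i(\chi_{E_u^c}-\chi_{E_u})(y,z)={}&\sgn(z-u_i(y))\\
&+\sum_{j\ne i}(-1)^{i+j}\big\{\sgn(z-u_j(y))+\sgn(j-i)\big\}.
\end{align*}
Insert this in \eqref{H} and \eqref{F}, and put $t=r^2$. The result is
\begin{equation}\label{three}
F_{\ve,i}(f)=J(\cdot,u_i)\Big(\sqrt{\frac\pi\ve}\,[S_r(u_i)]_\ve+\sum_{j\ne i}(-1)^{i+j}C_{ij}(f)+\sqrt\ve\,B_i(u)\Big),
\end{equation}
where, with $X=(x,u_i(x))$ and $Y=(y,z)$,
\begin{align*}
S_r(u_i)(x)&=\frac1r\int p^0_{r^2}(X,Y)\sgn(z-u_i(y))\,dV(Y),\\
C_{ij}(f)(x)&=\sqrt{\pi\ve}\int_0^1r^{\ve-2}\int p^0_{r^2}(X,Y)\big\{\sgn(z-u_j(y))+\sgn(j-i)\big\}\,dV(Y)\,dr .
\end{align*}

The term $B_i$ comes from $p^1_t$ and from the times $t\ge1$. It is the integral of $\chi_{E_u^c}-\chi_{E_u}$ against a kernel whose derivatives are all bounded independently of $\ve$. After integration in $z$, it is a sum of terms $\int_\Gamma b(x,u_i(x),y,u_j(y))\,dy$, where $b$ has the same kind of bounds. By \eqref{comp}, $B_i$ and its derivative are bounded as maps into $\cY$.

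For the other two terms we take $X=(x,\zeta)$ and $Y=(x+rw,\zeta+r\tau)$, and write
$$
p^0_{r^2}(X,Y)\,dV(Y)=\cK(r,x,\zeta,w,\tau)\,dw\,d\tau .
$$
The function $d(X,Y)^2/r^2$ is a positive quadratic form in $(w,\tau)$, with coefficients that depend smoothly on $X$ and $(rw,r\tau)$. Hence $\cK$ is smooth up to $r=0$, and each of its derivatives is bounded by $Ce^{-c(|w|^2+\tau^2)}$. Moreover, $\cK(0,x,\zeta,\cdot,\cdot)$ is even in $(w,\tau)$, and
\begin{equation}\label{K0}
\cK(0,x,0,w,\tau)=\frac{e^{-\tau^2/4}}{\sqrt{4\pi}}\,\mathsf G_x(w),\qquad
\mathsf G_x(w)=\frac{\sqrt{\det\gamma_0(x)}}{(4\pi)^{(n-1)/2}}\,e^{-\gamma_0(x)(w,w)/4}.
\end{equation}

\subsection{A single sheet}

\begin{lemma}\label{single}
For a scalar function $u$ in a small ball of $\cX$, whose radius does not depend on $\ve$,
$$
\sqrt\pi\,[S_r(u)]_\ve=(\cA_\ve-V)u+\mathcal E(u),
$$
where $\mathcal E$ is of class $C^1$ and
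$$
\|\mathcal E(u)\|_\cY\le C(\ve+\|u\|_\cX^2),\qquad\|D\mathcal E(u)\|_{\cX\to\cY}\le C(\ve+\|u\|_\cX).
$$
\end{lemma}

\begin{proof}
Let $\Psi(r,x,\zeta,w,q)=\int\sgn(\tau-q)\,\cK\,d\tau$. Each derivative of $\Psi$ is bounded by $Ce^{-c|w|^2}$. With
\begin{equation}\label{Q}
Q_ru(x,w)=\frac{u(x+rw)-u(x)-r\nabla u(x)\cdot w}{r^2},
\end{equation}
we have
$$
S_r(u)=\frac1r\int\Psi(r,x,u,w,\nabla u\cdot w+rQ_ru)\,dw .
$$
The function $\Psi(0,x,u,w,\nabla u\cdot w)$ is odd in $w$, so its integral vanishes. Subtracting it, we find
\begin{equation}\label{S}
S_r(u)=\int_0^1\!\!\int\big(\pp_r\Psi+Q_ru\;\pp_q\Psi\big)(\theta r,x,u,w,\nabla u\cdot w+\theta rQ_ru)\,dw\,d\theta .
\end{equation}

Formula \eqref{S} extends to $r=0$, with $Q_0u=\frac12D^2u(w,w)$. We have
\begin{equation}\label{S0}
\sqrt\pi\,S_0(u)=H(u),
\end{equation}
where $H(u)$ is the mean curvature of the graph, normalized as the first variation of area in the upward direction. This is the expansion behind the threshold scheme for mean curvature flow \cite{evans}. To check it, take normal coordinates at $X$ in which the graph is $z=\frac12\mathsf A(y,y)+o(|y|^2)$. There the heat kernel is Euclidean up to a relative error $O(t+|Y|^2)$, and the Gaussian integral gives $S_0=-\operatorname{tr}\mathsf A/\sqrt\pi$. In particular $S_0(0)=0$ and $\sqrt\pi\,DS_0(0)=L$.

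We now apply Taylor's formula in $u$ to $[S_r(u)]_\ve$.

\medskip
\noindent{\bf The second derivative.} The arguments $u$ and $\nabla u\cdot w+\theta rQ_ru$ in \eqref{S} are linear in $u$. By \eqref{Q1}, their norms in $B^m$ are at most $C(1+|w|)\|u\|_{m+1}$. Apart from these arguments, \eqref{S} is affine in $Q_ru$. So \eqref{comp} gives
\begin{align*}
\|D^2S_r(u)[v,v']\|_m\le C\int e^{-c|w|^2}\Big\{&(1+\|Q_ru\|_m)\|v\|_{m+1}\|v'\|_{m+1}\\
&+\|Q_rv\|_m\|v'\|_{m+1}+\|Q_rv'\|_m\|v\|_{m+1}\Big\}\,dw .
\end{align*}
By \eqref{Q2}, the average of the right hand side is at most $C\|v\|_\cX\|v'\|_\cX$.

\medskip
\noindent{\bf The value at zero.} The function $S_r(0)$ is smooth in $(r,x)$ and vanishes for $r=0$. Hence $\|[S_r(0)]_\ve\|_m\le C[r]_\ve\le C\ve$.

\medskip
\noindent{\bf The derivative at zero.} From \eqref{S},
$$
DS_r(0)v=\int_0^1\!\!\int\Big(v\,\pp_\zeta\pp_r\Psi+(\nabla v\cdot w+\theta rQ_rv)\,\pp_q\pp_r\Psi+Q_rv\,\pp_q\Psi\Big)\,dw\,d\theta,
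$$
where the derivatives of $\Psi$ are evaluated at $(\theta r,x,0,w,0)$. Drop the term $\theta rQ_rv$, and replace $\theta r$ by $0$ in the coefficients. By \eqref{Q2}, the error has norm $O(r^{1/2}\|v\|_{m+3/2})$ in $B^m$. By \eqref{K0}, $\pp_q\Psi(0,x,0,w,0)=-\mathsf G_x(w)/\sqrt\pi$. Therefore
$$
\sqrt\pi\,DS_r(0)v=-\int\mathsf G_x\,Q_rv\,dw+\mathsf D_1v+O(r^{1/2}\|v\|_{m+3/2}),
$$
where $\mathsf D_1$ is a first order differential operator that does not depend on $r$.

The heat kernel of $\Gamma$ can be split and rescaled in the same way. This gives a kernel $\cK^\Gamma(r,x,w)$ with $\cK^\Gamma(0,x,\cdot)=\mathsf G_x$. Since $\mathsf G_x$ is even,
\begin{align*}
\frac{e^{r^2\Delta_\Gamma}v-v}{r^2}&=\int\Big(\frac{\nabla v\cdot w}r+Q_rv\Big)\cK^\Gamma\,dw+O(r\|v\|_m)\\
&=\int\mathsf G_x\,Q_rv\,dw+\mathsf D_2v+O(r^{1/2}\|v\|_{m+3/2}),
\end{align*}
with $\mathsf D_2$ of the same type as $\mathsf D_1$. Adding the two expansions, we obtain
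$$
\sqrt\pi\,DS_r(0)v=\frac{v-e^{r^2\Delta_\Gamma}v}{r^2}+(\mathsf D_1+\mathsf D_2)v+O(r^{1/2}\|v\|_{m+3/2}).
$$
Letting $r\to0$ for smooth $v$ and using \eqref{S0}, we see that $\mathsf D_1+\mathsf D_2=-V$. Finally we average in $r$. Since $[r^{1/2}]_\ve\le2\ve$ and $\|v\|_{m+3/2}\le\|v\|_\cX$,
$$
\big\|\sqrt\pi\,[DS_r(0)v]_\ve-(\cA_\ve-V)v\big\|_\cY\le C\ve\|v\|_\cX .
$$
The three estimates together prove the lemma.
\end{proof}

\subsection{Interaction between two sheets}

\begin{lemma}\label{interaction}
For $j\ne i$, the map $C_{ij}:\cO_R\to\cY$ is of class $C^1$. As $\ve\to0$, the difference
$$
C_{ij}(f)-\frac2{f_j-f_i}
$$
tends to zero in $\cY$, and its derivative tends to zero in the norm of operators from $\cX$ to $\cY$. Both limits are uniform in $\cO_R$.
\end{lemma}

\begin{proof}
We treat $j>i$; the other case follows by reversing the sign of $z$. Let $\Psi^+=2\int_q^\infty\cK\,d\tau$. For $q\ge0$, each derivative of $\Psi^+$ is bounded by $Ce^{-c(|w|^2+q^2)}$. The substitution $r=\sqrt\ve\lambda$ gives
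$$
C_{ij}(f)=\sqrt\pi\,\ve^{\ve/2}\int_0^{1/\sqrt\ve}\lambda^{\ve-2}\int\Psi^+\Big(\sqrt\ve\lambda,\,x,\,\sqrt\ve f_i,\,w,\,\frac h\lambda\Big)\,dw\,d\lambda,
$$
where $h=f_j(x+\sqrt\ve\lambda w)-f_i(x)$.

By \eqref{gap}, $h\ge1/(2R)$ on the support of the integrand. In this range, each derivative of the inner integrand with respect to $(x,f_i,h)$ is bounded by $Ce^{-c|w|^2-c/\lambda^2}$. Also $\|h\|_m\le C$. By \eqref{comp}, the $B^m$ norms of the full integrand, and of its first two derivatives with respect to $f$, are dominated by the integrable function
$$
C(\lambda^{-2}+\lambda^{-3/2})\,e^{-c|w|^2-c/\lambda^2}.
$$
Furthermore, for every $v\in\cX$,
$$
\|v(\cdot+\sqrt\ve\lambda w)-v\|_m\le C\sqrt\ve\,\lambda|w|\,\|v\|_\cX .
$$
So for fixed $(\lambda,w)$ the integrand and its first derivative converge as $\ve\to0$, uniformly in $\cO_R$. By dominated convergence and \eqref{K0}, the limit of $C_{ij}(f)$ is
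$$
\int_0^\infty\lambda^{-2}\int_{(f_j-f_i)/\lambda}^\infty e^{-\tau^2/4}\,d\tau\,d\lambda
=\frac1{f_j-f_i}\int_0^\infty\tau e^{-\tau^2/4}\,d\tau=\frac2{f_j-f_i},
$$
and the derivatives converge as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop expansion}]
Apply Lemma~\ref{single} with $u=\sqrt\ve f_i$. The first term in the parentheses of \eqref{three} equals $(\cA_\ve-V)f_i$, up to an error which is $O(\sqrt\ve)$ together with its derivative. By Lemma~\ref{interaction}, the second term converges, together with its derivative, to
$$
2\sum_{j\ne i}\frac{(-1)^{i+j}}{f_j-f_i}=\pp_iU(f).
$$
The third term is $O(\sqrt\ve)$ in the same sense, and so is $J(\cdot,u_i)-1$. Since $\cY$ is an algebra, the proposition follows.
\end{proof}

\section{Linear theory}\label{sect linear}

Let $T_0(a)=L+\rho^{-2}D^2U(a)$. Choose eigenfunctions $\varphi_l$ for the $\kappa_l$, orthonormal in $L^2(\rho^{-2}dx)$. Choose orthonormal eigenvectors $e_j$ of $-D^2U(a)$, with eigenvalues $\mu_j(a)$. Then
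\begin{equation}\label{diag}
T_0(a)(\varphi_le_j)=(\kappa_l-\mu_j(a))\,\rho^{-2}\varphi_le_j .
\end{equation}
The space $\cN$ is spanned by the $\varphi_le_j$ with $l\ge2$. Hence for $a\in D$ the operator $T_0(a)$ maps $\cN$ into $\cN^*$ injectively.

\begin{proof}[Proof of Proposition \ref{prop linear}]
Let $\psi\in\cX\cap\cN$. The operator $T_\ve(a)$ is symmetric, so $|\int\rho\,T_\ve(a)\psi|\le C\|\psi\|_{L^2}$. Together with Lemma~\ref{symbol}, this gives
\begin{equation}\label{apriori}
\|\psi\|_\cX\le C\big(\|PT_\ve(a)\psi\|_\cY+\|\psi\|_\cY\big).
\end{equation}

We claim that the last term can be removed for small $\ve$. Otherwise there are sequences $\ve\to0$, $a_\ve\to a\in D$ and $\psi_\ve\in\cX\cap\cN$ with
$$
\|\psi_\ve\|_\cY=1,\qquad\|PT_\ve(a_\ve)\psi_\ve\|_\cY\to0 .
$$
By \eqref{apriori}, $\psi_\ve$ is bounded in $B^{m+3/2}$, which embeds compactly in $\cY$. So a subsequence converges in $\cY$ to some $\psi\in\cN$ with $\psi\ne0$. Testing against smooth functions and using Lemma~\ref{symbol}, we get $PT_0(a)\psi=0$. Since $T_0(a)\psi\in\cN^*$, this says that $T_0(a)\psi=0$, contrary to \eqref{diag}. The claim is proved.

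The operator $T_\ve(a):\cX\to\cY$ is a compact perturbation of $1+\cA_\ve$, so it is Fredholm of index zero. The spaces $\cN$ and $\cN^*$ both have codimension $k$. Thus $PT_\ve(a)$ has index zero between them, and being injective it is invertible.
\end{proof}

\section{The Morse index}\label{sect index}

\begin{proof}[Proof of Proposition \ref{prop index}]
Normal velocities and vertical velocities of the sheets differ by nonvanishing factors. So $\Ind(E_{\sqrt\ve f_\ve})$ is the index of the quadratic form $\langle DF_\ve(f_\ve)v,v\rangle$ on $H^\sigma(\Gamma;\R^k)$, where $\langle\cdot,\cdot\rangle$ is the product of $L^2(\Gamma)$.

By Proposition~\ref{prop expansion},
$$
DF_\ve(f_\ve)=T_\ve(a^*)+\mathsf B_\ve,\qquad\beta_\ve:=\|\mathsf B_\ve\|_{\cX\to\cY}\to0 .
$$
The operator $DF_\ve(f_\ve)$ is a Hessian, so $\mathsf B_\ve$ is symmetric. For $i\ge j$, the definition of the norms gives
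$$
\|\Pi_i\mathsf B_\ve\Pi_j\|_{L^2\to L^2}\le\beta_\ve\,2^{-im+j(m+2\sigma)}=\beta_\ve\,2^{(i+j)\sigma}\,2^{-|i-j|(m+\sigma)} .
$$
By symmetry, the last bound also holds for $i<j$. Summing over $i$ and $j$ with the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{form}
|\langle\mathsf B_\ve v,v\rangle|\le C\beta_\ve\|v\|_{H^\sigma}^2\le C\beta_\ve\,\langle(1+\cA_\ve)v,v\rangle .
\end{equation}

\medskip
\noindent{\bf Upper bound.} Let $\mathcal V$ be the span of the $\varphi_le_j$ with $\kappa_l\le\mu_j$, so that $\dim\mathcal V=N_k$. Let $\mathcal V^\perp$ be its orthogonal complement in $L^2(\rho^{-2}dx)$. By \eqref{diag}, the form of $T_0(a^*)$ is positive definite on $\mathcal V^\perp$. We claim that the same is true for $DF_\ve(f_\ve)$ when $\ve$ is small.

If not, there are $v_\ve\in\mathcal V^\perp$ with $\|v_\ve\|_{L^2}=1$ and $\langle DF_\ve(f_\ve)v_\ve,v_\ve\rangle\le0$, along a sequence $\ve\to0$. By \eqref{form}, $\langle\cA_\ve v_\ve,v_\ve\rangle$ is bounded. Hence $v_\ve$ is bounded in $H^{3/4}$, and a subsequence converges in $L^2$ to some $v\in\mathcal V^\perp$ with $v\ne0$. Expand in eigenfunctions of $\Delta_\Gamma$. Lemma~\ref{symbol} and Fatou's lemma yield
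$$
\int_\Gamma|\nabla v|^2\le\liminf\,\langle\cA_\ve v_\ve,v_\ve\rangle .
$$
Using \eqref{form} once more, we get $\langle T_0(a^*)v,v\rangle\le0$, a contradiction. So the index is at most $N_k$.

\medskip
\noindent{\bf Lower bound.} On the span of the $\varphi_le_j$ with $\kappa_l<\mu_j$, the forms converge to that of $T_0(a^*)$, which is negative definite there. By \eqref{reg}, the equality $\kappa_l=\mu_j$ requires $l=1$ and $\mu_j=-1$. This happens for at most $k-2$ values of $j$, because $0$ and $1$ are among the $\mu_j$. So the index is at least $N_k-(k-2)$.
\end{proof}

\section{Generic metrics}\label{sect generic}

Let $\mathcal S$ be the set of metrics on $M$ having a connected, separating, embedded minimal hypersurface on which \eqref{rho} has a solution.

\begin{lemma}\label{nonempty}
The set $\mathcal S$ is nonempty. If $M=S^n$, it contains a neighbourhood of the round metric.
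\end{lemma}

\begin{proof}
On an equator of the round sphere we have $V=n-1$, and $\rho=(n-1)^{-1/2}$ solves \eqref{rho}. On any $M$, identify a collar of the boundary of a coordinate ball with a band around this equator, and extend the metric of the band to $M$. This gives an element of $\mathcal S$.

The equators of the round sphere form a compact manifold of critical points of the area, and their Jacobi fields are exactly the tangent vectors to this manifold. For $g$ near the round metric, the Lyapunov--Schmidt reduction produces a function on this manifold. Its critical points give $g$-minimal hypersurfaces smoothly close to equators; see \cite{white}. On such a hypersurface, the induced metric and $V$ are close to those of the equator.

The linearization of \eqref{rho} on the equator is $\Delta+2(n-1)$. It is invertible, since the eigenvalues of $-\Delta$ on $S^{n-1}$ are $0,\,n-1,\,2n,\dots$ The implicit function theorem then gives a solution of \eqref{rho} for $g$.
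\end{proof}

\begin{lemma}\label{perturb}
Let $\rho$ solve \eqref{rho} on a minimal hypersurface $\Gamma$ of $(M,g)$. There are smooth families of metrics $g_\tau$ and of functions $\rho_\tau$, for $|\tau|<1$, with $g_0=g$ and $\rho_0=\rho$, such that $\Gamma$ is $g_\tau$-minimal and $\rho_\tau$ solves \eqref{rho} for $g_\tau$. For all but countably many $\tau$, the pair $(\Gamma,\rho_\tau)$ is $k$-regular for every $k$.
\end{lemma}

\begin{proof}
Take $h\in C^\infty(M)$ with $h=-z^2/(2(n-1)\rho^2)$ near $\Gamma$, and let $g_\tau=e^{2\tau h}g$. Both $h$ and $dh$ vanish on $\Gamma$. So the induced metric and the second fundamental form do not change, while $\Ric(\nu,\nu)$ changes by $-(n-1)\tau h_{zz}=\tau\rho^{-2}$. Thus $V_\tau=V+\tau\rho^{-2}$, and $\rho_\tau=\rho/\sqrt{1+\tau}$ solves \eqref{rho}. The eigenfunctions $\varphi_l$ do not change, and the eigenvalues satisfy
$$
\kappa_l(\tau)+1=\frac{\kappa_l+1}{1+\tau}.
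$$
For $l\ge2$ this is strictly decreasing in $\tau$. The numbers $\mu_j$ depend only on $k$. So each choice of $k$, $j$ and $l\ge2$ excludes at most one value of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Let $\cU_0\subset\mathcal S$ be the set of metrics having a $2$-regular pair $(\Gamma,\rho)$ with $\Gamma$ separating. For $k=2$ the numbers $\mu_j$ are $0$ and $1$. So $2$-regularity says that $L$ and $L-\rho^{-2}$ are invertible. These operators are, up to sign, the linearizations of the minimal surface equation and of \eqref{rho}.

By the implicit function theorem, each metric in $\cU_0$ has an open neighbourhood $\mathcal W\subset\cU_0$ carrying a continuous, locally unique branch of $2$-regular pairs $(\Gamma_g,\rho_g)$. For each $k$, consider the set of $g\in\mathcal W$ for which this pair is $k$-regular. It is open, since the $\kappa_l$ are continuous in $g$ and tend to infinity with $l$. It is dense, by Lemma~\ref{perturb} and the local uniqueness of the branch. Hence, for $g$ outside a meager subset of $\mathcal W$, the pair $(\Gamma_g,\rho_g)$ is $k$-regular for all $k$.

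The space of metrics is separable and metrizable, so countably many such sets $\mathcal W$ cover $\cU_0$. Let $\cU$ be the interior of the closure of $\cU_0$. Then $\cU\setminus\cU_0$ is nowhere dense. Therefore the set $\mathcal G$ of metrics in $\cU$ having a separating pair which is $k$-regular for all $k$ is residual in $\cU$.

By Lemma~\ref{perturb}, $\mathcal S$ is contained in the closure of $\cU_0$. By Lemma~\ref{nonempty}, $\cU$ is then nonempty, and it contains the round metric when $M=S^n$. For $g\in\mathcal G$, the conclusion is given by Theorem~\ref{teo2}.
\end{proof}

\appendix

\section{Function spaces}\label{app}

The spaces $B^b$ are real interpolation spaces between Sobolev spaces. In charts they coincide with the Euclidean spaces $B^b_{2,1}$, whose norms are translation invariant. We use charts only for the three fixed exponents $m$, $m+1$ and $m+2$.

Since $m>(n-1)/2$, the space $B^m$ is an algebra. Moreover, there is $N$ such that for every smooth function $G(x,y)$ with bounded derivatives, and every vector valued $v\in B^m$,
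\begin{equation}\label{comp}
\|G(\cdot,v)\|_m\le C\|G\|_{C^N}(1+\|v\|_m)^N ;
\end{equation}
see \cite[Chapters 4 and 5]{rs}. Applying \eqref{comp} to the derivatives of $G$ shows that the map $v\mapsto G(\cdot,v)$ is smooth on $B^m$, with bounds of the same form for its derivatives. When $G$ is defined only near the range of $v$, we first multiply it by a cut-off function.

\begin{lemma}
For $0<r\le1$ and $0<\ve\le\frac12$, the quotient \eqref{Q} satisfies
\begin{gather}
\|rQ_rv\|_m\le C|w|\,\|v\|_{m+1},\label{Q1}\\
\|rQ_rv\|_m\le C(1+|w|)^2r^{1/2}\|v\|_{m+3/2},\qquad
\big[\,\|Q_rv\|_m\big]_\ve\le C(1+|w|)^2\|v\|_\cX.\label{Q2}
\end{gather}
\end{lemma}

\begin{proof}
Taylor's formula and translation invariance give \eqref{Q1}, and also $\|Q_rv\|_m\le C|w|^2\|v\|_{m+2}$. Apply both bounds to each $\Pi_jv$ and add:
$$
\|Q_rv\|_m\le C(1+|w|)^2\sum_j\min(4^j,2^j/r)\,2^{jm}\|\Pi_jv\|_{L^2}.
$$
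Now $\min(4^j,2^j/r)\le2^{3j/2}r^{-1/2}$. Splitting the average at $r=2^{-j}$, we also find
$$
\big[\min(4^j,2^j/r)\big]_\ve\le2^{j(2-\ve)}\Big(1+\frac\ve{1-\ve}\Big).
$$
These two inequalities prove \eqref{Q2}.
\end{proof}

\begin{lemma}\label{symbol}
We have $\cA_\ve=\omega_\ve(-\Delta_\Gamma)$, where $\omega_\ve\ge0$ and
$$
0\le\lambda-\omega_\ve(\lambda)\le\ve\lambda^2\quad(\lambda\ge0),\qquad
\tfrac12\lambda^\sigma\le\omega_\ve(\lambda)\le2\lambda^\sigma\quad(\lambda\ge1).
$$
Consequently, with constants independent of $\ve$:
\begin{itemize}
\item $1+\cA_\ve:\cX\to\cY$ is an isomorphism;
\item $\langle(1+\cA_\ve)v,v\rangle$ is comparable to $\|v\|^2_{H^\sigma}$;
\item $\|(\cA_\ve+\Delta_\Gamma)v\|_b\le C\ve\|v\|_{b+4}$.
\end{itemize}
\end{lemma}

\begin{proof}
By definition, $\omega_\ve(\lambda)=[r^{-2}(1-e^{-r^2\lambda})]_\ve$. The first estimate follows from
$$
0\le\lambda-r^{-2}(1-e^{-r^2\lambda})\le\tfrac12r^2\lambda^2 .
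$$
Let $\lambda\ge1$. The range $r\le\lambda^{-1/2}$ contributes between $(1-e^{-1})\lambda^\sigma$ and $\lambda^\sigma$ to the average. The remaining range contributes at most
$$
\ve\int_{\lambda^{-1/2}}^\infty r^{\ve-3}\,dr\le\lambda^\sigma .
$$
This proves the second estimate. The consequences follow by applying these bounds on the range of each $\Pi_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bgv} N. Berline, E. Getzler, M. Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem{crs} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

\bibitem{cfs} M. Caselli, E. Florit-Simon, J. Serra, \emph{Yau's conjecture for nonlocal minimal surfaces}, arXiv:2306.07100.

\bibitem{cdsv} H. Chan, S. Dipierro, J. Serra, E. Valdinoci, \emph{Nonlocal approximation of minimal surfaces: optimal estimates from stability}, arXiv:2308.06328.

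\bibitem{cm} O. Chodosh, C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020), 213--328.

\bibitem{dpw} J. D\'avila, M. del Pino, J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018), 111--175; we refer to the arXiv version of February 2014.

\bibitem{ddsv} L. De Gaspari, S. Dipierro, O. Savin, E. Valdinoci, \emph{Nonlocal approximation of stable minimal surfaces with prescribed number of connected components}, arXiv:2611.33476.

\bibitem{pkwy} M. del Pino, M. Kowalczyk, J. Wei, J. Yang, \emph{Interface foliation near minimal submanifolds in Riemannian manifolds with positive Ricci curvature}, Geom. Funct. Anal. 20 (2010), 918--957.

\bibitem{dstv} S. Dipierro, J. Serra, R. Tsiamis, E. Valdinoci, \emph{Stable $s$-minimal hypersurfaces in dimensions seven and eight}, arXiv:2611.17249.

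\bibitem{evans} L. C. Evans, \emph{Convergence of an algorithm for mean curvature motion}, Indiana Univ. Math. J. 42 (1993), 533--557.

\bibitem{fs} E. Florit-Simon, \emph{Weyl law and convergence in the classical limit for min-max nonlocal minimal surfaces}, arXiv:2406.12162.

\bibitem{rs} T. Runst, W. Sickel, \emph{Sobolev spaces of fractional order, Nemytskij operators, and nonlinear partial differential equations}, de Gruyter, 1996.

\bibitem{sharp} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017), 317--339.

\bibitem{ww} K. Wang, J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019), 1044--1119.

\bibitem{white} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991), 161--200.

\bibitem{zhou} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020), 767--820.

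\end{thebibliography}

\end{document}
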